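\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amscd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}

\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\SL}{SL}

\renewcommand{\phi}{\varphi}

\begin{document}

\title[Characterisation of $p$-adic analytic groups]{A cohomological
  characterisation of $p$-adic analytic pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $p$ be a prime.  By a theorem of Lubotzky and Mann, a pro-$p$
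  group $G$ is $p$-adic analytic if and only if $\dim H^1(H,\F_p)$
  stays bounded as $H$ runs through the open subgroups of~$G$.  We
  prove that the same is true with $H^i$ in place of $H^1$, for any
  single degree $i \geq 1$ below the cohomological dimension of~$G$.

  In degree two the method gives a classification.  The generator
  numbers of the open subgroups of a finitely generated pro-$p$ group
  $G$ satisfy $d(H) = \rho \lvert G:H \rvert + O(1)$, for some real
  number $\rho$, if and only if $G$ is $p$-adic analytic, free or
  Demushkin.  This completes the solution of a problem of Iwasawa, who
  asked for all pro-$p$ groups with $d(H) - n = \lvert G:H \rvert
  (d(G)-n)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime.  Much of the structure of a pro-$p$ group is
encoded in numerical invariants of its open subgroups.  The model
result is due to Lubotzky and Mann~\cite{LuMa87}, who built on the
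work of Lazard~\cite{La65}: a pro-$p$ group $G$ is $p$-adic analytic
if and only if it has \emph{finite rank}, that is, if and only if the
minimal numbers of generators $d(H)$ of its open subgroups $H$ are
bounded.  We refer to~\cite{DidSMaSe99} for this theory.  Klopsch and
Snopce~\cite{KlSn14} proposed that, for odd $p$, the equation $d(G) =
\dim(G)$ singles out the uniform groups among the torsion-free
analytic ones, and Gonz\'alez-S\'anchez and
Zugadi-Reizabal~\cite{GoZu14} confirmed this for $p \geq 5$.

There are two other classical families in which $d(H)$ is under
control.  For $n \in \N$ let $\cE_n$ be the class of finitely
generated pro-$p$ groups $G$ such that
\begin{equation} \label{equ:iwasawa}
  d(H) - n = \lvert G:H \rvert \, (d(G) - n) \qquad
  \text{for all open subgroups $H \leq G$.}
\end{equation}
Free pro-$p$ groups belong to $\cE_1$, by Schreier's formula, and it
is well known that this characterises them.  Demushkin groups belong
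to~$\cE_2$.  Recall that a finitely generated pro-$p$ group $G$ is a
\emph{Demushkin group} if $H^2(G,\F_p) \cong \F_p$ and the cup product
on $H^1(G,\F_p)$ is non-degenerate; examples are the pro-$p$
completions of closed orientable surface groups of positive genus and
the maximal pro-$p$ Galois groups of $p$-adic fields containing the
$p$th roots of unity.

Iwasawa asked for a determination of $\cE_n$ for every $n$; see
\cite{DuLa83,KlSn11}.  Dummit and Labute~\cite{DuLa83} showed that
torsion-free \emph{one-relator} groups in $\cE_2$ are Demushkin
groups; see also Andozhskii~\cite{An73}.  Klopsch and
Snopce~\cite{KlSn11}, following~\cite{Sn09}, found all the
\emph{analytic} groups in $\cE_n$, and in~\cite{KlSn14} they related
their list to hereditarily uniform groups.  Beyond such special
classes the problem appears to have remained open for every $n \geq
2$.

\subsection{Main results} \label{sec:main-results}
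We write $h^i(G) = \dim H^i(G,\F_p)$.  Thus $h^1(G) = d(G)$, and
$h^2(G)$ is the minimal number of defining relations of~$G$.  The
cohomological dimension of $G$ is denoted by $\cd(G)$; it is infinite
if $G$ has torsion.  Our first result extends the theorem of Lubotzky
and Mann to all degrees.

\begin{thm} \label{thm:analytic} Let $i \geq 1$ and let $G$ be a
  pro-$p$ group with $\cd(G) > i$.  Then $G$ is $p$-adic analytic if
  and only if $h^i(H)$ is bounded as $H$ runs through the open
  subgroups of~$G$.
\end{thm}

No finiteness property is assumed, and nothing is assumed about the
cohomology in other degrees.  The hypothesis on $\cd(G)$ cannot be
weakened for $i \geq 2$; see Example~\ref{exa:top-degree}.

Theorem~\ref{thm:analytic} is a consequence of a more precise
statement.  If $h^j(G)$ is finite for $0 \leq j \leq n$, then the same
holds for every open subgroup $H \leq G$, and one can form the
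\emph{partial Euler characteristic} $\chi_n(H) = \sum_{j=0}^n (-1)^j
h^j(H)$.  Below, $O(1)$ stands for a quantity that is bounded
independently of the open subgroup~$H$.

\begin{thm} \label{thm:main} Let $i \geq 2$ and let $G$ be a pro-$p$
  group.  The following are equivalent.
  \begin{enumerate}
  \item[(a)] The numbers $h^i(H)$, for open $H \leq G$, are bounded.
  \item[(b)] The kernels of the restriction maps $H^i(H,\F_p) \to
    H^i(H',\F_p)$, for open subgroups $H' \leq H \leq G$ with $\lvert
    H:H' \rvert = p$, have bounded dimension.
  \end{enumerate}
  If $h^j(G)$ is finite for all $j < i$, they are also equivalent to
  the following.
  \begin{enumerate}
  \item[(c)] There is a real number $\rho$ such that $\chi_{i-1}(H) =
    \rho \lvert G:H \rvert + O(1)$.
  \end{enumerate}
  Suppose that these conditions hold and that $G$ does not have finite
  rank.  Then $\cd(G) \leq i$, and $h^i(H)$ takes the same value on
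  all sufficiently small open subgroups~$H$.
\end{thm}

Condition (c) should be compared with two known criteria.  If $\chi_n$
is exactly multiplicative on open subgroups, then $\cd(G) \leq n$; see
Koch~\cite[Ch.~5]{Ko02}.  Schmidt~\cite{Sc96} proved that the same
conclusion holds for an infinite group $G$ with $\chi_n(H) = \chi_n(G)
\lvert G:H \rvert + O(1)$.  In Theorem~\ref{thm:main} the slope is not
prescribed, and it is this freedom that admits the analytic groups and
the groups of dimension $n+1$.

In degree two we can identify the groups completely.

\begin{thm} \label{thm:degree-two} Let $G$ be a finitely generated
  pro-$p$ group.  The following are equivalent.
  \begin{enumerate}
  \item There is a real number $\rho$ such that $d(H) = \rho \lvert
    G:H \rvert + O(1)$.
  \item The open subgroups of $G$ have boundedly many defining
    relations.
  \item $G$ is $p$-adic analytic, or free pro-$p$, or a Demushkin
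    group.
  \end{enumerate}
\end{thm}

Note that (3) describes $G$ itself, and not merely an open subgroup.
Together with the classification in~\cite{KlSn11}, which supplies the
groups in (3) below, the theorem solves Iwasawa's problem for all $n$
and all~$p$.

\begin{cor} \label{cor:iwasawa} Let $n \in \N$ and let $G \neq 1$ be a
  finitely generated pro-$p$ group.  Then $G \in \cE_n$ if and only if
  one of the following holds:
  \begin{enumerate}
  \item $n=1$ and $G$ is free pro-$p$;
  \item $n=2$ and $G$ is a Demushkin group;
  \item $G$ is one of the following metabelian groups:
    \begin{enumerate}
    \item[(i)] $\Z_p^n$;
    \item[(ii)] $\Z_p \ltimes \Z_p^{n-1}$ with $n \geq 2$, a generator
      of $\Z_p$ acting as a scalar $\lambda$, where $\lambda = 1+p^s$
      with $s \geq 1$ if $p$ is odd, and $\lambda = -1$ or $\lambda =
      \pm (1+2^s)$ with $s \geq 2$ if $p=2$;
    \item[(iii)] $C_3 \ltimes \Z_3[\omega]$, for $p=3$ and $n=2$, a
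      generator of $C_3$ acting as the primitive cube root of
      unity~$\omega$.
    \end{enumerate}
  \end{enumerate}
  In particular, for $n \geq 3$ every group in $\cE_n$ is $p$-adic
  analytic.
\end{cor}

The proof of Theorem~\ref{thm:main} is an extremal argument.  In a
group of infinite rank, small open normal subgroups have many
characters of order $p$, and condition (b) forces most of these to
interact trivially with any given class of degree $i-1$.  We then
choose a subgroup for which a kernel in (b) is as large as possible.
It turns out that this kernel is the same for all maximal subgroups,
and that the extremal property is passed on to them.

\subsection{Some applications} \label{sec:applications}
Torsion-free analytic pro-$p$ groups are Poincar\'e duality groups,
by~\cite{La65,Se65}.  Theorem~\ref{thm:analytic} shows at once that
they can be recognised among Poincar\'e duality groups in any one
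intermediate degree.

\begin{cor} \label{cor:poincare} Let $G$ be a pro-$p$ Poincar\'e
  duality group of dimension $n$ which is not $p$-adic analytic.  Then
  $h^i$ is unbounded on the open subgroups of $G$, for every $i$ with
  $0 < i < n$.
\end{cor}

The results carry over to profinite groups, for instance to absolute
Galois groups, and to abstract groups.

\begin{cor} \label{cor:profinite} Let $i \geq 1$ and let $G$ be a
  profinite group such that $\dim H^i(H,\F_p)$ is bounded on the open
  subgroups $H \leq G$.  Then $\cd_p(G) \leq i$, or the Sylow pro-$p$
  subgroups of $G$ are $p$-adic analytic.
\end{cor}

\begin{cor} \label{cor:abstract} Let $\Gamma$ be a finitely generated
  group, and let $\Delta$ run through the subnormal subgroups of
  $p$-power index in~$\Gamma$.  Suppose that $\dim H^2(\Delta,\F_p)$
  is bounded, or that $\dim H^1(\Delta,\F_p) = \rho \lvert
  \Gamma:\Delta \rvert + O(1)$ for some~$\rho$.  Then the pro-$p$
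  completion of $\Gamma$ is $p$-adic analytic, free or Demushkin.
\end{cor}

The closest result for abstract groups that we know of is due to
Fruchter and Morales~\cite{FrMo22}.  They proved that a finitely
generated \emph{residually free} group with finite virtual second
Betti number is free abelian, free or a surface group, and they
treated higher degrees for limit groups.  Their proof rests on the
structure theory of these groups.  Corollary~\ref{cor:abstract} gives
the corresponding trichotomy, at the level of pro-$p$ completions, for
all finitely generated groups.

\subsection{Notation}
Subgroups of profinite groups are closed, and generators are
topological generators.  We put $d(G) = \infty$ if $G$ is not finitely
generated.  A \emph{module} for a pro-$p$ group $K$ is a
finite-dimensional $\F_p$-vector space with a continuous linear
$K$-action; all its composition factors are trivial.  We abbreviate
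$H^j(K) = H^j(K,\F_p)$.  Restriction and corestriction are denoted by
$\res$ and $\cores$.  For a non-zero character $\theta \in H^1(K)$ we
write $K_\theta = \ker \theta$; these are the maximal subgroups
of~$K$.


\section{Pro-$p$ groups with bounded cohomology} \label{sec:bounded}

\subsection{} We begin with some general tools.  The following facts
about a pro-$p$ group $K$ are used freely; see \cite[Ch.~I]{Se97} and
\cite[Ch.~I and~III]{NeScWi08}.  Corestriction to $K$ commutes with
connecting homomorphisms, is invariant under conjugation by elements
of $K$, and satisfies $\cores(\res \alpha \cup \beta) = \alpha \cup
\cores \beta$.  For a proper open subgroup we have $\cores \circ \res
= 0$.  Every class of positive degree restricts to zero on all
sufficiently small open subgroups.  We have $\cd(K) \leq j$ if and
only if $H^{j+1}(K) = 0$, and in this case corestriction between open
subgroups is surjective in degree~$j$.

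For $0 \neq \theta \in H^1(K)$ let
\begin{displaymath}
  A_\theta = \F_p[K/K_\theta] = \F_p[s]/(s^p), \qquad
  \text{where $g \in K$ acts as $(1+s)^{\theta(g)}$.}
\end{displaymath}
We regard $\F_p$ as a submodule of $A_\theta$ via $1 \mapsto s^{p-1}$.
By Shapiro's lemma, $H^j(K, V \otimes A_\theta) \cong H^j(K_\theta,V)$
for every module~$V$.  Under this isomorphism the inclusion $\F_p \to
A_\theta$ induces $\res$, the augmentation $A_\theta \to \F_p$ induces
$\cores$, and multiplication by $1+s$ induces conjugation by a
generator of $K/K_\theta$.  If $\theta \in H^1(K)$ is arbitrary and $g
\in K$ acts on $\F_p[s]/(s^2)$ as $1 + \theta(g)s$, then the
connecting homomorphisms of
\begin{equation} \label{equ:two-step}
  0 \to V \to V \otimes \F_p[s]/(s^2) \to V \to 0
\end{equation}
are given, up to sign, by the cup product with~$\theta$.  The same
holds over any finite field of characteristic~$p$.

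\begin{lem} \label{lem:invariant} Let $N$ be an open normal subgroup
  of a pro-$p$ group $K$, let $j \geq 1$, and let $\alpha \in H^j(N)$
  be fixed by~$K$.  Let $F$ be a finite field of characteristic $p$,
  and suppose that $0 \neq \theta \in H^1(K,F)$ vanishes on~$N$.  Then
  $\cores \alpha \in \theta \cup H^{j-1}(K,F)$.
\end{lem}

\begin{proof}
  Let $g \in K$ act on $V = F[s]/(s^2)$ as $1+\theta(g)s$.  Since $N$
  acts trivially, $H^j(N,V) = V \otimes_{\F_p} H^j(N)$, and we obtain
  an $F$-linear map
  \begin{displaymath}
    \sigma \colon V \to H^j(K,V), \qquad v \mapsto \cores(v \otimes
    \alpha).
  \end{displaymath}
  As $\alpha$ is fixed by $K$, we have $\sigma(gv) = \sigma(v)$ for
  all $g \in K$.  Taking $v=1$ and $\theta(g) \neq 0$ gives $\sigma(s)
  = 0$.  But $\sigma(s)$ is the image of $\cores \alpha$ under the map
  $H^j(K,F) \to H^j(K,V)$ induced by $F \cong Fs \subseteq V$, and the
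  kernel of this map is $\theta \cup H^{j-1}(K,F)$.
\end{proof}

\begin{lem} \label{lem:surjective} If $\cores \colon H^j(K_\theta) \to
  H^j(K)$ is surjective, then $\res \colon H^{j+1}(K) \to
  H^{j+1}(K_\theta)$ is injective.
\end{lem}

\begin{proof}
  Put $A = A_\theta$.  We show by induction on $l$ that $H^j(K,A) \to
  H^j(K,A/s^lA)$ is surjective for $1 \leq l \leq p-1$.  For $l=1$
  this is the hypothesis.  Let $l>1$ and $\xi \in H^j(K,A/s^lA)$.
  After subtracting a class coming from $H^j(K,A)$, we may assume that
  $\xi$ maps to zero in $H^j(K)$.  Then $\xi$ is the image of some
  $\xi' \in H^j(K,A/s^{l-1}A)$ under multiplication by~$s$.  If $\xi''
  \in H^j(K,A)$ lifts $\xi'$, then $s\xi''$ lifts~$\xi$.  The case
  $l=p-1$ says that the connecting map $H^j(K,A/\F_p) \to H^{j+1}(K)$
  is zero, and this is the assertion.
\end{proof}

The next lemma is linear algebra.  The second half of its proof is the
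classical way of producing linear spaces of zeros from Chevalley's
theorem: homogeneous polynomials of positive degree over $\F_p$ have a
non-trivial common zero if the number of variables exceeds the sum of
their degrees~\cite[Ch.~I, \S 2]{Se73}.

\begin{lem} \label{lem:multilinear} For all $j,a,n \in \N$ there is a
  number $w$ with the following property.  Let $W$ and $U$ be
  $\F_p$-vector spaces with $w \leq \dim W < \infty$.  Let $\phi
  \colon W^j \to U$ be a symmetric $j$-linear map such that every
  linear map $\phi(x_1, \ldots, x_{j-1}, \,\cdot\,)$ has rank at
  most~$a$.  Then $\phi$ vanishes identically on some $n$-dimensional
  subspace of~$W$.
\end{lem}

\begin{proof}
  We first show that the values of $\phi$ span a space of dimension at
  most $a_j$, where $a_1 = a$ and $a_j = a_{j-1}(a+a_{j-1})$.  Let $j
  > 1$, put $b = a_{j-1}$, and write the values as $\phi(x,y)$ with $x
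  \in W$ and $y \in Y = W^{j-1}$.  We have $\dim \phi(W,y) \leq a$
  and, by induction, $\dim \langle \phi(x,Y) \rangle \leq b$.
  Starting from $U_0 = 0$, choose for as long as possible pairs
  $(x_l,y_l)$ with $\phi(x_l,y_l) \notin U_{l-1}$, and put
  \begin{displaymath}
    U_l = U_{l-1} + \langle \phi(x_l,Y) \rangle + \phi(W,y_l).
  \end{displaymath}
  Assume that $b+1$ steps can be made.  For $x = \sum_{l=1}^{b+1}
  \lambda_l x_l$ we have $\phi(x,y_l) \in U_l$ and
  \begin{displaymath}
    \phi(x,y_l) \equiv \lambda_l \phi(x_l,y_l) + \sum_{r>l} \lambda_r
    \phi(x_r,y_l) \pmod{U_{l-1}}.
  \end{displaymath}
  Choosing $\lambda_{b+1}, \ldots, \lambda_1$ in this order, we can
  arrange that $\phi(x,y_l) \notin U_{l-1}$ for all~$l$.  Then
  $\phi(x,Y)$ contains $b+1$ independent vectors, a contradiction.
  Hence the process stops after at most $b$ steps, and the values of
  $\phi$ lie in a space of dimension at most $b(a+b)$.

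  Now suppose that $\phi$ vanishes on a subspace with basis $z_1,
  \ldots, z_l$, where $0 \leq l<n$.  We can enlarge this subspace if a
  complement to it contains a non-zero solution $z$ of the equations
  \begin{displaymath}
    \phi(z, \ldots, z, z_{c_1}, \ldots, z_{c_r}) = 0 \qquad (0 \leq r <
    j, \quad 1 \leq c_1, \ldots, c_r \leq l).
  \end{displaymath}
  These amount to at most $a_j j n^j$ homogeneous scalar equations of
  degrees between $1$ and~$j$.  By Chevalley's theorem, $w = n + a_j
  j^2 n^j$ suffices.
\end{proof}

We also record the easy direction of Theorem~\ref{thm:analytic}, which
is well known.

\begin{lem} \label{lem:finite-rank} If $G$ has finite rank, then for
  each $j$ the numbers $h^j(H)$, for open $H \leq G$, are bounded.
\end{lem}

\begin{proof}
  Let $r$ be the rank of $G$ and let $U$ be a uniform open normal
  subgroup.  By \cite[Theorem~3.10]{DidSMaSe99}, the torsion-free
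  group $H \cap U$ has a powerful characteristic open subgroup $L$
  whose index is bounded in terms of $p$ and~$r$.  Then $L$ is uniform
  and normal of bounded index in~$H$.  By a theorem of Lazard,
  $H^*(L)$ is an exterior algebra on at most $r$ generators; see
  \cite[Theorem~5.1.5]{SyWe00}.  The Hochschild--Serre spectral
  sequence now gives a bound for $h^j(H)$.
\end{proof}

\subsection{} \label{sec:setting} From here to the end of
Section~\ref{sec:extremal} we fix $i \geq 2$ and a pro-$p$ group $G$
\emph{of infinite rank} that satisfies condition (b) of
Theorem~\ref{thm:main}.  The letter $K$ always denotes an open
subgroup of~$G$.  For $0 \neq \theta \in H^1(K)$ we put
\begin{displaymath}
  T(K,\theta) = \ker \big( \res \colon H^i(K) \to H^i(K_\theta) \big).
\end{displaymath}
This space contains $\theta \cup H^{i-1}(K)$, and it is the image of
the connecting map $H^{i-1}(K,A_\theta/\F_p) \to H^i(K)$.  By
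hypothesis there is $C \in \N$ such that
\begin{equation} \label{equ:C}
  \dim T(K,\theta) \leq C \qquad \text{for all $K$ and $\theta$.}
\end{equation}
All constants below may depend on $G$, $i$ and~$C$.

We need subgroups which have many generators and keep them on the way
down.  Define
\begin{displaymath}
  \mu(K) = \min \{ d(K \cap N) \mid N \text{ an open normal subgroup
    of } G \} \in \N \cup \{\infty\}.
\end{displaymath}
Clearly $d(K) \geq \mu(K)$, and $\mu(K \cap N) \geq \mu(K)$ for every
open normal $N \trianglelefteq G$.  If $K' \leq K$ has index $p^a$,
then $\mu(K') \geq \mu(K) - a$.  By \cite[Corollary~3.14]{DidSMaSe99},
a pro-$p$ group has finite rank if it has a base of neighbourhoods of
$1$ consisting of open normal subgroups with boundedly many
generators.  Hence for each $m$ we have $\mu(N) \geq m$ for all
sufficiently small open normal $N \trianglelefteq G$.

By a \emph{chain} in $K$ we mean a series $K = K_0 > K_1 > \ldots >
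K_r$ with $\lvert K_l : K_{l+1} \rvert = p$, each term of which is the
intersection of $K$ with an open normal subgroup of~$G$.  Then
$\mu(K_l) \geq \mu(K)$ for all~$l$.  Intersecting $K$ with chief
series of finite quotients of $G$, we see that every chain can be
prolonged so that its last term lies in any prescribed open subgroup.

\begin{lem} \label{lem:modules} Let $V$ be a $K$-module of dimension
  at most $v$, and let $N$ be the kernel of the action.  Then $\lvert
  K:N \rvert \leq p^{v^2}$, and the kernel of $\res \colon H^i(K,V)
  \to H^i(N,V)$ has dimension at most $Cv^3$.  For every submodule $V'
  \subseteq V$ the connecting map $H^{i-1}(K,V/V') \to H^i(K,V')$ has
  rank at most $Cv^3$.
\end{lem}

\begin{proof}
  The bound for the index is clear.  For a module $X$ on which $N$
  acts trivially, let $Z(X)$ be the kernel of $H^i(K,X) \to H^i(N,X)$.
  Repeated use of \eqref{equ:C} gives $\dim Z(\F_p) \leq Cv^2$.  An
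  exact sequence $0 \to X' \to X \to X'' \to 0$ of such modules splits
  over $N$.  Thus $H^i(N,X') \to H^i(N,X)$ is injective, and $Z(X')
  \to Z(X) \to Z(X'')$ is exact.  By induction, $\dim Z(X) \leq Cv^2
  \dim X$.  Finally, the connecting map in the statement vanishes over
  $N$, so that its image lies in $Z(V')$.
\end{proof}

Condition \eqref{equ:C} bounds the rank of the cup product $H^{i-1}(K)
\times H^1(K) \to H^i(K)$ when the second factor is fixed.  We now
bound it when the first factor is fixed.  For $i=2$ this follows from
graded commutativity, but in general it requires an argument.  For
$\gamma \in H^{i-1}(K,V)$ we call
\begin{displaymath}
  b(\gamma) = \dim \big( \gamma \cup H^1(K) \big)
\end{displaymath}
the \emph{breadth} of~$\gamma$.

\begin{pro} \label{pro:breadth} For each $v \in \N$ there is a number
  $R(v)$ such that $b(\gamma) \leq R(v)$ whenever $\mu(K) \geq R(v)$,
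  $\dim V \leq v$ and $\gamma \in H^{i-1}(K,V)$.
\end{pro}

\begin{proof}
  First consider $V = \F_p$.  Breadth is subadditive and invariant
  under conjugation.  By \eqref{equ:C}, restriction to a maximal
  subgroup lowers it by at most~$C$.  Call a finite-dimensional
  subspace $S \subseteq H^{i-1}(K)$ \emph{$m$-broad} if $\mu(K) \geq
  m$ and $b(\gamma) \geq m$ for all non-zero $\gamma \in S$.

  Suppose that $m > C$ and that $S$ is $m$-broad of dimension $C+1$.
  The annihilators in $H^1(K)$ of the non-zero elements of $S$ are
  fewer than $p^m$ subspaces, each of codimension at least $m$, so
  they do not cover $H^1(K)$.  For $\theta$ outside their union the
  cup product with $\theta$ embeds $S$ into $T(K,\theta)$, contrary to
  \eqref{equ:C}.  Hence there is a largest $e \geq 0$ such that, for
  every $m$, some open subgroup has an $m$-broad subspace of
  dimension~$e$.  Choose $m_0 \in \N$ such that there is no
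  $m_0$-broad subspace of dimension $e+1$, and put $m = 2m_0 + C$.

  \smallskip

  \noindent \emph{Claim.} If $S \subseteq H^{i-1}(K)$ is $m$-broad of
  dimension $e$, then $\gamma \cup \eta \neq 0$ for all non-zero
  $\gamma \in S$ and $\eta \in H^1(K)$.  In particular, $b(\gamma) =
  d(K) \geq \mu(K)$.

  \smallskip

  \noindent \emph{Proof of the claim.} Assume that $\gamma \cup \eta =
  0$, and put $A = A_\eta$.  By \eqref{equ:two-step}, $\gamma$ lifts
  to $H^{i-1}(K,A/s^2A)$.  Multiplication by $s^{p-2}$ maps $A/s^2A$
  to $A$, and it takes this lift to a class $\gamma' \in H^{i-1}(K,A)
  = H^{i-1}(K_\eta)$ with $s\gamma' = \res \gamma$.  In other words,
  $(g-1)\gamma' = \res \gamma$ for some $g \in K$.

  The restriction to $K_\eta$ of any non-zero element of $S$ has
  breadth at least $m-C = 2m_0$.  In particular, $\dim (\res S) = e$.
  Since $g$ fixes $\res S$ pointwise, $\gamma' \notin \res S$.  If
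  $\xi \in c\gamma' + \res S$ with $0 \neq c \in \F_p$, then $(g-1)\xi
  = c \res \gamma$, whence $2b(\xi) \geq 2m_0$.  As $\mu(K_\eta) \geq
  m-1 \geq m_0$, the space $\F_p \gamma' + \res S$ is $m_0$-broad of
  dimension $e+1$.  This contradiction proves the claim.

  \smallskip

  Choose $K$ and an $(m+C)$-broad subspace $S \subseteq H^{i-1}(K)$ of
  dimension $e$, and let $K_0 > K_1 > \ldots > K_r$ be a chain in~$K$.
  If the restriction of $S$ to $K_l$ is $(m+C)$-broad of dimension
  $e$, then its restriction to $K_{l+1}$ is $m$-broad of
  dimension~$e$.  Since $\mu(K_{l+1}) \geq m+C$, the claim shows that
  it is again $(m+C)$-broad.  Thus $S$ restricts injectively to $K_r$,
  for every chain.  But $i-1 \geq 1$, so $S$ restricts to zero on
  small open subgroups.  Therefore $e=0$.  This means that $b(\gamma)
  < m_0$ whenever $\mu(K) \geq m_0$ and $\gamma \in H^{i-1}(K)$.

  For general $V$ put $R(v) = vm_0 + Cv^3 + v^2$, and let $N$ be the
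  kernel of the action of $K$ on~$V$.  Then $\mu(N) \geq \mu(K) - v^2
  \geq m_0$.  The restriction of $\gamma$ to $N$ has at most $v$
  components in $H^{i-1}(N)$.  Hence the restriction of $\gamma \cup
  H^1(K)$ has dimension at most $vm_0$, and Lemma~\ref{lem:modules}
  gives $b(\gamma) \leq vm_0 + Cv^3$.
\end{proof}

\subsection{} Next we show that a given class of degree $i-1$ is a
corestriction from many maximal subgroups.  For $p=2$ the only
obstruction is a cup product.  For odd $p$ there are $p-1$ successive
obstructions, and we remove them one at a time.

\begin{pro} \label{pro:generic} For each $v \in \N$ there is a number
  $w(v)$ with the following property.  Suppose that $\mu(K) \geq
  w(v)$, that $\gamma \in H^{i-1}(K,V)$ for a module $V$ with $\dim V
  \leq v$, and that $W \subseteq H^1(K)$ is a subspace with $\dim W
  \geq w(v)$.  Then there is a non-zero $\theta \in W$ such that
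  $\gamma \in \cores H^{i-1}(K_\theta,V)$.
\end{pro}

\begin{proof}
  Put $v' = 2^p v$ and assume that $\mu(K) \geq R(v')$.  We may take
  $W$ to be finite-dimensional.  Let $E$ be the elementary abelian
  quotient of $K$ dual to $W$, and let $I$ be the augmentation ideal
  of~$\F_p[E]$.  We say that $\gamma$ is \emph{$j$-liftable over $W$}
  if it lies in the image of
  \begin{displaymath}
    H^{i-1}(K, V \otimes \F_p[E]/I^j) \to H^{i-1}(K,V).
  \end{displaymath}
  This is automatic for $j=1$.  If $W$ is spanned by a single
  character $\theta \neq 0$, then $\F_p[E]/I^p = A_\theta$, and being
  $p$-liftable is the desired conclusion.  It therefore suffices to
  prove the following, and to apply it $p-1$ times.

  \smallskip

  \noindent \emph{Claim.} Let $1 \leq j \leq p-1$ and $n \in \N$.  If
  $\gamma$ is $j$-liftable over $W$ and $\dim W$ is large enough in
  terms of $v$ and $n$, then $\gamma$ is $(j+1)$-liftable over some
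  $n$-dimensional subspace of~$W$.

  \smallskip

  \noindent \emph{Proof of the claim.} Fix a lift $\gamma_j \in
  H^{i-1}(K, V \otimes \F_p[E]/I^j)$.  The obstruction to lifting it
  one step further is its image
  \begin{displaymath}
    o \in H^i(K, V \otimes I^j/I^{j+1}) = H^i(K,V) \otimes I^j/I^{j+1}
  \end{displaymath}
  under the connecting map.  Let $B = \F_p[s_1, \ldots, s_j]/(s_1^2,
  \ldots, s_j^2)$.  Any $\theta_1, \ldots, \theta_j \in W$ define a
  ring homomorphism
  \begin{displaymath}
    \pi \colon \F_p[E]/I^{j+1} \to B, \qquad g \mapsto \prod_{l=1}^j
    (1 + \theta_l(g) s_l) \quad (g \in E),
  \end{displaymath}
  through which $K$ acts on~$B$.  On $I^j/I^{j+1}$ it is given by $x
  \mapsto \lambda(x) s_1 \cdots s_j$, where $\lambda =
  \lambda_{\theta_1, \ldots, \theta_j}$ is the linear functional with
  \begin{displaymath}
    \lambda \big( (g_1-1) \cdots (g_j-1) \big) = \sum_{\sigma \in
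      \mathrm{Sym}(j)} \prod_{l=1}^j \theta_{\sigma(l)}(g_l).
  \end{displaymath}
  These functionals span the dual of $I^j/I^{j+1}$.  Indeed, this
  space has a basis consisting of the monomials $\prod_c
  (e_c-1)^{n_c}$ of degree $j$, where the $e_c$ form a basis of~$E$.
  If $\theta_1, \ldots, \theta_j$ are taken from the dual basis with
  multiplicities $n_c$, then $\lambda$ takes the value $\prod_c n_c!$
  on this monomial and vanishes on the others, and $\prod_c n_c! \neq
  0$ because $j<p$.  We obtain a symmetric $j$-linear map
  \begin{displaymath}
    \phi \colon W^j \to H^i(K,V), \qquad \phi(\theta_1, \ldots,
    \theta_j) = (\mathrm{id} \otimes \lambda_{\theta_1, \ldots,
      \theta_j})(o),
  \end{displaymath}
  which vanishes if and only if $o=0$.  The construction is natural
  in~$W$.  Hence $\gamma$ is $(j+1)$-liftable over every subspace of
  $W$ on which $\phi$ vanishes.

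  Fix $\theta_1, \ldots, \theta_{j-1}$ and put $B' = B/s_jB$.  The map
  $\pi$ induces a commutative diagram of $K$-modules
  \begin{displaymath}
    \begin{CD}
      0 @>>> I^j/I^{j+1} @>>> \F_p[E]/I^{j+1} @>>> \F_p[E]/I^j @>>> 0
      \\
      @. @VV{\iota \circ \lambda}V @VV{\pi}V @VVV \\
      0 @>>> B' @>{s_j}>> B @>>> B' @>>> 0,
    \end{CD}
  \end{displaymath}
  where $\iota \colon \F_p \to B'$ sends $1$ to $s_1 \cdots s_{j-1}$.
  The module $B'$, the map $\iota$ and the image $\gamma' \in
  H^{i-1}(K, V \otimes B')$ of $\gamma_j$ do not depend on~$\theta_j$.
  The lower row is of the form \eqref{equ:two-step}, for the
  character~$\theta_j$.  Tensoring with $V$ and comparing connecting
  maps, we find that
  \begin{displaymath}
    \iota_* \, \phi(\theta_1, \ldots, \theta_j) = \pm \, \gamma' \cup
    \theta_j .
  \end{displaymath}
  By Proposition~\ref{pro:breadth} the right-hand side has rank at
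  most $R(v')$, as a function of~$\theta_j$.  The kernel of $\iota_*
  \colon H^i(K,V) \to H^i(K, V \otimes B')$ is the image of a
  connecting map, so it has dimension at most $Cv'^3$ by
  Lemma~\ref{lem:modules}.  Thus Lemma~\ref{lem:multilinear} applies
  to $\phi$ with $a = R(v') + Cv'^3$, and the claim follows.
\end{proof}

If $\psi, \theta \in H^1(K)$ are linearly independent, then $\psi$
restricts to a non-zero character of $K_\theta$, which we again denote
by~$\psi$.  The following observation is used twice.

\begin{lem} \label{lem:squeeze} Let $\psi, \theta \in H^1(K)$ be
  linearly independent, and let $T \subseteq \cores T(K_\theta,\psi)$
  be a subspace with $\dim T \geq \dim T(K_\theta,\psi)$.  Then
  $\cores$ maps $T(K_\theta,\psi)$ bijectively onto $T$, and $T
  \subseteq \theta \cup H^{i-1}(K)$.
\end{lem}

\begin{proof}
  The first assertion follows by comparing dimensions.  The space
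  $T(K_\theta,\psi)$ is stable under $K$, because $K_\theta \cap
  K_\psi$ is normal in~$K$.  Corestriction is injective on it and
  invariant under conjugation, so $K$ acts trivially on it.  Now apply
  Lemma~\ref{lem:invariant}.
\end{proof}

\begin{lem} \label{lem:step} There is a number $m_1$ with the
  following property.  Suppose that $\mu(K) \geq m_1$.  Let $W
  \subseteq H^1(K)$ be a subspace of codimension at most $2$, let
  $\psi \in H^1(K) \setminus W$, and let $D \subseteq H^{i-1}(K)$ be a
  subspace of dimension at most $Cp^3$.  Then there is a non-zero
  $\theta \in W$ such that
  \begin{displaymath}
    \theta \cup D = 0 \qquad \text{and} \qquad T(K,\psi) \subseteq
    \cores T(K_\theta,\psi).
  \end{displaymath}
\end{lem}

\begin{proof}
  Let $\delta$ denote the connecting map of $0 \to \F_p \to A_\psi \to
  A_\psi/\F_p \to 0$.  Choose $C$ classes $\gamma_l \in
  H^{i-1}(K,A_\psi/\F_p)$ whose images under $\delta$ span
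  $T(K,\psi)$, and $Cp^3$ classes $\beta_l$ which span~$D$.  Together
  they form one class with coefficients in
  \begin{displaymath}
    V = (A_\psi/\F_p)^C \oplus \F_p^{\,Cp^3}.
  \end{displaymath}
  Put $m_1 = w(\dim V) + 2$.  By Proposition~\ref{pro:generic} there
  is a non-zero $\theta \in W$ such that $\gamma_l = \cores \gamma_l'$
  and $\beta_l = \cores \beta_l'$ for suitable classes on~$K_\theta$.
  Then $\theta \cup \beta_l = \cores(\res \theta \cup \beta_l') = 0$.
  Moreover, $\delta \gamma_l = \cores \delta \gamma_l'$, and $\delta
  \gamma_l' \in T(K_\theta,\psi)$ because $\psi$ is not a multiple
  of~$\theta$.
\end{proof}

\subsection{} \label{sec:extremal} We can now carry out the extremal
argument.

\begin{pro} \label{pro:torsion-free} The group $G$ is torsion-free.
\end{pro}

\begin{proof}
  Assume that $x \in G$ has order $p$.  Consider the pairs $(K,\psi)$
  with $x \in K$, $\psi \in H^1(K)$ and $\psi(x) \neq 0$.  Among them
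  $\mu(K)$ takes arbitrarily large values: if $N \trianglelefteq G$ is
  open and $x \notin N$, then $K = \langle x \rangle N$ has such a
  character, and $\mu(K) \geq \mu(N)/p$ by Schreier's inequality.  The
  maximum of $\dim T(K,\psi)$ over these pairs, subject to $\mu(K)
  \geq m$, is a non-increasing function of~$m$.  Choose $m \geq m_1$
  beyond which it is constant, and a pair $(K,\psi)$ with $\mu(K) \geq
  m+1$ at which this constant value is attained.

  Apply Lemma~\ref{lem:step} with $D = 0$ and $W = \{ \theta \mid
  \theta(x) = 0 \}$.  We obtain $\theta \neq 0$ with $\theta(x)=0$ and
  $T(K,\psi) \subseteq \cores T(K_\theta,\psi)$.  The pair
  $(K_\theta,\psi)$ is again of the kind considered, and
  $\mu(K_\theta) \geq m$.  Hence $\dim T(K_\theta,\psi) \leq \dim
  T(K,\psi)$, and Lemma~\ref{lem:squeeze} yields $T(K,\psi) \subseteq
  \theta \cup H^{i-1}(K)$.  So $T(K,\psi)$ restricts to zero on
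  $\langle x \rangle$.  On the other hand, $\langle x \rangle$ maps
  isomorphically onto $K/K_\psi$.  The inflation of a non-zero element
  of $H^i(K/K_\psi) \cong \F_p$ therefore lies in $T(K,\psi)$ and is
  non-zero on $\langle x \rangle$.  This is a contradiction.
\end{proof}

Now consider all pairs $(K,\psi)$ with $0 \neq \psi \in H^1(K)$.
Choose $m_2 \geq m_1$ beyond which the non-increasing function
\begin{displaymath}
  m \mapsto \max \{ \dim T(K,\psi) \mid \mu(K) \geq m \}
\end{displaymath}
is constant, and let $t$ be this constant value.  We call $K$
\emph{extremal} if $\mu(K) \geq m_2+1$ and $\dim T(K,\psi) = t$ for
some~$\psi$.  Extremal subgroups exist by construction.

\begin{pro} \label{pro:extremal} Let $K$ be extremal.  Then the space
  $T(K) := T(K,\eta)$ does not depend on the non-zero character $\eta
  \in H^1(K)$.  Moreover, for every such $\eta$ there is a non-zero
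  $\theta \in H^1(K_\eta)$ such that $\cores$ maps $T(K_\eta,\theta)$
  bijectively onto~$T(K)$.
\end{pro}

\begin{proof}
  Let $T = T(K,\psi)$ have dimension $t$, and let $0 \neq \eta \in
  H^1(K)$.  The subspace $Z = \cores H^{i-1}(K_\eta)$ of $H^{i-1}(K)$
  is the kernel of the connecting map attached to the augmentation
  $A_\eta \to \F_p$.  By Lemma~\ref{lem:modules} it has a complement
  $D$ with $\dim D \leq Cp^3$.  Let $W$ be a complement to the span of
  $\psi$ and $\eta$ in $H^1(K)$, and take $\theta \in W$ as in
  Lemma~\ref{lem:step}.

  Since $\mu(K_\theta) \geq m_2$, we have $\dim T(K_\theta,\psi) \leq
  t$.  Thus Lemma~\ref{lem:squeeze} gives $T \subseteq \theta \cup
  H^{i-1}(K)$.  Using $\theta \cup D = 0$ and the projection formula,
  we deduce that
  \begin{displaymath}
    T \subseteq \theta \cup Z = \cores \big( \theta \cup
    H^{i-1}(K_\eta) \big) \subseteq \cores T(K_\eta,\theta).
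  \end{displaymath}
  As $\mu(K_\eta) \geq m_2$, we also have $\dim T(K_\eta,\theta) \leq
  t$.  A second application of Lemma~\ref{lem:squeeze} shows that
  $\cores$ maps $T(K_\eta,\theta)$ bijectively onto $T$, and that
  \begin{displaymath}
    T \subseteq \eta \cup H^{i-1}(K) \subseteq T(K,\eta).
  \end{displaymath}
  Finally, $\dim T(K,\eta) \leq t$ forces $T(K,\eta) = T$.
\end{proof}

\begin{pro} \label{pro:conclusion} We have $\cd(G) \leq i$ and $h^i(H)
  \leq t$ for all open $H \leq G$.  If $K$ is extremal, then $h^i(H) =
  t$ for all open $H \leq K$.
\end{pro}

\begin{proof}
  Let $K$ be extremal and let $K_0 > K_1 > \ldots > K_r$ be a chain
  in~$K$.  Recall that $\mu(K_l) \geq \mu(K)$.  By
  Proposition~\ref{pro:extremal} and induction, every $K_l$ is
  extremal and $\cores$ maps $T(K_{l+1})$ bijectively onto~$T(K_l)$.

  We claim that $H^i(K_l) = T(K_l)$.  Let $0 \neq \alpha \in
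  H^i(K_l)$, and prolong the chain so that $\alpha$ restricts to zero
  on its last term.  Let $n \geq l$ be maximal such that the
  restriction $\alpha_n$ of $\alpha$ to $K_n$ is non-zero.  Then
  $\alpha_n \in T(K_n)$, so the corestriction of $\alpha_n$ to $K_l$
  is non-zero.  Since $\cores \circ \res = 0$ for proper subgroups,
  this forces $n=l$, and the claim follows.

  Thus all the maps $\cores \colon H^i(K_{l+1}) \to H^i(K_l)$ are
  bijective.  By Lemma~\ref{lem:surjective}, $H^{i+1}(K)$ restricts
  injectively to the last term of every chain.  Hence $H^{i+1}(K) = 0$
  and $\cd(K) \leq i$.  By a theorem of Serre~\cite{Se65}, a
  torsion-free pro-$p$ group has the same cohomological dimension as
  its open subgroups.  Proposition~\ref{pro:torsion-free} therefore
  gives $\cd(G) \leq i$.

  Consequently corestriction is surjective in degree~$i$.  Given an
  open subgroup $H \leq G$, choose a chain with $K_r \leq H$.  Then
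  $h^i(H) \leq h^i(K_r) = t$.  If $H \leq K$, then also $h^i(H) \geq
  h^i(K) = t$.
\end{proof}

\subsection{} We drop the standing assumptions of
Section~\ref{sec:setting} and prove the first two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Clearly (a) implies~(b).  Suppose that (b) holds.  If $G$ has finite
  rank, then (a) follows from Lemma~\ref{lem:finite-rank}.  Otherwise
  Proposition~\ref{pro:conclusion} yields (a) as well as the last
  assertion of the theorem.

  Now suppose that $h^j(G)$ is finite for $j<i$, and that (a) holds.
  If $G$ has finite rank, then (c) holds with $\rho = 0$, by
  Lemma~\ref{lem:finite-rank}.  Otherwise $\cd(G) \leq i$, so that
  $\chi_i$ is the full Euler characteristic and hence multiplicative.
  This gives
  \begin{displaymath}
    \chi_{i-1}(H) = \chi_i(G) \lvert G:H \rvert - (-1)^i h^i(H),
  \end{displaymath}
  and (c) follows.

  It remains to show that (c) implies~(b).  For an open subgroup $H$
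  and an $H$-module $V$ put
  \begin{displaymath}
    e(V) = \sum_{j=0}^{i-1} (-1)^{i-1-j} \dim H^j(H,V).
  \end{displaymath}
  For a submodule $V' \subseteq V$, the long exact sequence shows that
  $e(V') + e(V/V') - e(V)$ is the rank of the connecting map
  $H^{i-1}(H,V/V') \to H^i(H,V')$.  In particular, $e$ is subadditive.
  Hence, for $0 \neq \theta \in H^1(H)$, the kernel of $H^i(H) \to
  H^i(H_\theta)$ has dimension
  \begin{align*}
    e(\F_p) + e(A_\theta/\F_p) - e(A_\theta) & \leq p \, e(\F_p) -
    e(A_\theta) \\ & = (-1)^{i-1} \big( p \, \chi_{i-1}(H) -
    \chi_{i-1}(H_\theta) \big).
  \end{align*}
  By (c), the right-hand side is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
  Recall that $G$ is $p$-adic analytic if and only if it has finite
  rank~\cite{LuMa87}.  For $i=1$ there is nothing more to prove.  For
  $i \geq 2$ combine Theorem~\ref{thm:main} with
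  Lemma~\ref{lem:finite-rank}.
\end{proof}

\begin{example} \label{exa:top-degree} Let $i \geq 2$, let $D$ be a
  Demushkin group with $d(D) \geq 3$, and put $G = D \times
  \Z_p^{i-2}$.  This is a Poincar\'e duality group of dimension $i$,
  so that $h^i(H) = 1$ for all open $H \leq G$.  But $G$ has infinite
  rank.  Hence the hypothesis $\cd(G) > i$ in
  Theorem~\ref{thm:analytic} cannot be replaced by $\cd(G) \geq i$.
  The restriction $i \geq 2$ in Theorem~\ref{thm:main} is also needed,
  because for $i=1$ every pro-$p$ group satisfies~(b).
\end{example}


\section{Demushkin groups and Iwasawa's problem} \label{sec:iwasawa}

In this section we specialise to degree two and then derive the
corollaries.  We use the standard facts that $C_2$ is the only finite
Demushkin group, that open subgroups of infinite Demushkin groups are
Demushkin groups, and that Demushkin groups belong to $\cE_2$; see
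\cite[Ch.~III, \S 9]{NeScWi08}.

\begin{proof}[Proof of Theorem~\ref{thm:degree-two}]
  Since $\chi_1(H) = 1 - d(H)$, the equivalence of (1) and (2) is the
  case $i=2$ of Theorem~\ref{thm:main}.  By
  Lemma~\ref{lem:finite-rank} and the facts just recalled, (3)
  implies~(2).

  Suppose that (2) holds and that $G$ is neither analytic nor free.
  By Theorem~\ref{thm:main} we have $\cd(G) = 2$, and there are an
  open subgroup $K$ and a number $t$ such that $h^2(H) = t$ for all
  open $H \leq K$.  As $\cd(K) = \cd(G) = 2$, we have $t \geq 1$.

  \smallskip

  \noindent \emph{Claim.} We have $t=1$.

  \smallskip

  \noindent \emph{Proof of the claim.} Let $N$ be the Frattini
  subgroup of $K$, which is open.  The map $\cores \colon H^2(N) \to
  H^2(K)$ is surjective, hence bijective, and so $K$ acts trivially
  on~$H^2(N)$.  By Lemma~\ref{lem:invariant},
  \begin{equation} \label{equ:all-fields}
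    H^2(K,F) = \theta \cup H^1(K,F)
  \end{equation}
  for every finite field $F$ of characteristic $p$ and every non-zero
  $\theta \in H^1(K,F)$.  Assume that there are two linearly
  independent functionals $f_1,f_2$ on~$H^2(K)$.  Let $M_1,M_2$ be the
  matrices of the bilinear forms $f_l(\theta \cup \psi)$ on the
  non-zero, finite-dimensional space $H^1(K)$.  The binary form
  $\det(x_1M_1 + x_2M_2)$ has a non-trivial zero $(c_1,c_2)$ over some
  finite field~$F$.  Thus the non-zero functional $c_1f_1 + c_2f_2$ on
  $H^2(K,F)$ vanishes on $\theta \cup H^1(K,F)$ for some $\theta \neq
  0$.  This contradicts \eqref{equ:all-fields} and proves the claim.

  \smallskip

  Now let $N \trianglelefteq G$ be open and contained both in $K$ and
  in the Frattini subgroup of~$G$.  Then $H^2(N) \cong \F_p$, so the
  pro-$p$ group $G$ acts trivially on it, and $\cores$ maps it onto
  $H^2(G) \neq 0$.  Hence $h^2(G) = 1$, and Lemma~\ref{lem:invariant}
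  shows that $\theta \cup H^1(G) \neq 0$ for every non-zero $\theta
  \in H^1(G)$.  Thus $G$ is a Demushkin group.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iwasawa}]
  By \cite[Theorem~1.1]{KlSn11}, the groups listed in (3) are
  precisely the pro-$p$ groups with $d(H) = n$ for all open
  subgroups~$H$.  So all the groups in the statement belong
  to~$\cE_n$.  Conversely, let $1 \neq G \in \cE_n$.

  Suppose that $G$ is finite.  Applying \eqref{equ:iwasawa} to the
  trivial subgroup and to a subgroup of order $p$, we get $n =
  p(n-1)$, whence $n=p=2$.  Then $\lvert G \rvert (2-d(G)) = 2$, so
  $G$ is the Demushkin group~$C_2$.

  Suppose that $G$ is infinite and of finite rank.  Then the left-hand
  side of \eqref{equ:iwasawa} is bounded while the index is not.  Thus
  $d(H) = n$ for all open $H$, and we are in case~(3).

  Finally, suppose that $G$ has infinite rank.  By
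  Theorem~\ref{thm:degree-two}, $G$ is free or Demushkin, and
  accordingly $G \in \cE_{n'}$ for $n'=1$ or $n'=2$.  Comparing the
  two formulae for a subgroup of index $p$ gives $n=n'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:profinite}]
  Let $P$ be a Sylow pro-$p$ subgroup of $G$, and let $H$ be an open
  subgroup of~$P$.  Then $H^i(H)$ is the direct limit of the spaces
  $H^i(U,\F_p)$, where $U$ runs through the open subgroups of $G$
  containing~$H$.  Hence $h^i(H)$ is bounded independently of~$H$.
  Since $\cd_p(G) = \cd(P)$, the assertion follows from
  Theorem~\ref{thm:analytic}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:abstract}]
  Let $G$ be the pro-$p$ completion of $\Gamma$, and let $H \leq G$ be
  open.  The preimage $\Delta$ of $H$ in $\Gamma$ is subnormal of
  index $\lvert G:H \rvert$, and $H$ is its pro-$p$ completion.  Thus
  $d(H) = \dim H^1(\Delta,\F_p)$.  A central extension of $H$ by
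  $\F_p$ is a pro-$p$ group, so it splits if it splits over~$\Delta$.
  Thus $h^2(H) \leq \dim H^2(\Delta,\F_p)$.  Now apply
  Theorem~\ref{thm:degree-two}.
\end{proof}

The following familiar example shows that the error term in
Theorem~\ref{thm:degree-two} cannot be relaxed to $O(\log \lvert G:H
\rvert)$.

\begin{example} \label{exa:log} Let $p$ be odd, let $G_n$ be the $n$th
  congruence subgroup of $\SL_2(\F_p[\![X]\!])$, and put $G = G_1$.
  This group contains an infinite elementary abelian subgroup, so it
  is not analytic, free or Demushkin.  Each factor $G_n/G_{n+1}$ is a
  copy of the perfect Lie algebra $\mathfrak{sl}_2(\F_p)$, and
  commutators induce the Lie bracket.  A subgroup $H$ of index $p^a$
  covers all but at most $a$ of these factors.  If $n \geq 2a+2$, it
  therefore covers the factors with indices $l$ and $n-l$ for some
  $l$, and so $[H,H]$ covers $G_n/G_{n+1}$.  Hence the Frattini
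  subgroup of $H$ contains $G_{2a+2}$, and $d(H) \leq 3(2a+1)$.
\end{example}

Two matters are left open.  For $i \geq 3$ we have not classified the
groups with $\cd(G) = i$ that occur in Theorem~\ref{thm:main}.
Secondly, in degree one it is enough to bound $d(N)$ for open
\emph{normal} subgroups $N$, whereas our proof makes essential use of
non-normal subgroups.

\begin{question}
  Let $i \geq 2$ and let $G$ be a pro-$p$ group with $\cd(G) > i$.
  Suppose that $h^i(N)$ is bounded as $N$ runs through the open normal
  subgroups of~$G$.  Must $G$ be $p$-adic analytic?
\end{question}

\end{document}
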